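\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\counterwithin{section}{part}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}
\newcommand{\CC}{\mathbb C}
\newcommand{\Ade}{\mathbb A}
\newcommand{\TT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
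\newcommand{\bK}{\mathbf K}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\aut}{\mathrm{aut}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rad}{rad}

\title{Langlands Functoriality as a Functor\\ for General Linear Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \cite{Dor}, Dor studies an Abelian category of automorphic representations of $\GL(2)$, and speculates that such categories for different groups are tied together by a coloured operad of multi-linear operations. We construct operations of this kind for all general linear groups.

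To every L-homomorphism $f$ between general linear groups over a non-Archimedean local field we attach a canonical bi-module $Y_f$, defined in terms of Whittaker functions. We prove that these bi-modules compose as the L-homomorphisms do, and that they carry standard modules to standard modules. When $f$ has central kernel, $Y_f$ satisfies Howe duality: the lift of any irreducible representation has a unique irreducible quotient, which is its Langlands transfer. Tensor products, symmetric powers, base change and automorphic induction thus become functors on the categories of all smooth representations. Over a function field, these functors preserve abstract automorphicity.
\end{abstract}

\tableofcontents

\part{Introduction}

Langlands functoriality attaches to a homomorphism of L-groups a map between sets of irreducible representations. It says nothing about morphisms, extensions or families. This paper addresses the question of whether that map comes from a functor.

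Globally, one first needs categories for the functor to act on. For $\GL(2)$ over a function field, Dor \cite{Dor0,Dor} introduced a category of \emph{abstractly automorphic} representations, and proved that parabolic induction from the torus lands in it. At the end of \cite[\S I.2]{Dor}, he suggests that there should be associative multi-linear operations relating such categories for different groups, some of them given by theta correspondences.

A theta correspondence is a functor because it has a kernel, the Weil representation. Most transfers have no Weil representation. We will construct a kernel for every transfer between \emph{linear groups}, by which we mean finite products of groups $\Res_{F'/F}\GL_n$ with $F'/F$ finite and separable. The trivial group is allowed.

We state the results in Section~\ref{sect:summary}, discuss earlier work in Section~\ref{sect:earlier}, and outline the paper in Section~\ref{sect:structure}.

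\section{Summary of Results}\label{sect:summary}

\subsection{The Local Kernel}

Let $F$ be a non-Archimedean local field of any characteristic, with residue field of size $q$. For a linear group $G$, which we identify with its $F$-points, let $\Mod(G)$ be the category of smooth complex representations and $\cH(G)$ the Hecke algebra. A Langlands parameter is a pair $\phi=(\lambda,N)$, where $\lambda$ is a semisimple parameter of the Weil group and $\Ad(\lambda(w))N=|w|N$. We write $\pi(\phi)$ for the corresponding irreducible representation, and $M(\phi)$ for the standard module with quotient $\pi(\phi)$. The $\lambda$ are the points of the Bernstein variety. The ring of functions on a connected component $\fs$ is denoted by $Z_\fs$.

Fix a non-degenerate character $\psi$ of a maximal unipotent subgroup $U\subseteq G$. Let $\cW(\lambda)$ be the space of smooth functions $w\colon G\to\CC$ with $w(ug)=\psi(u)w(g)$ on which the Bernstein center acts through $\lambda$. The same definition with values in $Z_\fs$ gives a family $\cW_\fs$, whose fibers are the $\cW(\lambda)$. For $\phi=(\lambda,N)$, the Whittaker model of $M(\phi)$ is a subspace
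\[
 M(\phi)\cong\cW(\phi)\subseteq\cW(\lambda).
\]

Let $f\colon{}^LH\to{}^LG$ be an L-homomorphism between linear groups. As usual, its restriction to the Weil group is required to be a semisimple parameter.

\begin{definition}\label{def:kernel}
For a component $\fs$ of $H$, let $Y_{f,\fs}$ be the space of $G\times H$-smooth, $Z_\fs$-linear maps
\[
 T\colon\cW_\fs\to\cW_{f\fs}\otimes_{Z_{f\fs}}Z_\fs
\]
whose fibers satisfy $T_\lambda(\cW(\phi))\subseteq\cW(f\phi)$ for every $\phi=(\lambda,N)$ with $\lambda\in\fs$. The \emph{kernel} of $f$ is the $(G,H)$-bi-module $Y_f=\bigoplus_\fs Y_{f,\fs}$. It defines a colimit-preserving functor
\[
 f_*\colon\Mod(H)\to\Mod(G),\qquad f_*V=Y_f\otimes_HV.
\]
\end{definition}

The maps $T$ are not required to be equivariant. The kernel depends only on the map $\phi\mapsto f\phi$ and the chosen characters $\psi$. Our main result is the following.

\begin{theorem}\label{thm:local}
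Let ${}^LH\xrightarrow{f}{}^LG\xrightarrow{g}{}^LG''$ be L-homomorphisms between linear groups.
\begin{enumerate}
\item The action on Whittaker functions is an isomorphism $\cH(G)\xrightarrow{\sim}Y_\id$.
\item Composition of maps is an isomorphism $Y_g\otimes_GY_f\xrightarrow{\sim}Y_{gf}$, and the higher $\Tor$ groups vanish. Hence $g_*f_*\cong(gf)_*$, associatively.
\item For every $\phi$, evaluation is an isomorphism $f_*\cW(\phi)\xrightarrow{\sim}\cW(f\phi)$, and the higher derived functors of $f_*$ vanish on $\cW(\phi)$.
\item \emph{(Howe duality.)} Suppose that $\ker(f\colon\widehat H\to\widehat G)$ is central. Then for every $\phi$, the representation $f_*\pi(\phi)$ has finite length and a unique maximal sub-module, with quotient $\pi(f\phi)$.
\end{enumerate}
\end{theorem}

\begin{example}
For the symmetric square from $\GL_2$ to $\GL_3$, the functor $f_*$ sends Steinberg to Steinberg. It sends the trivial representation to the quotient of $|\cdot|\times1\times|\cdot|^{-1}$ by Steinberg. This has length three, and its only irreducible quotient is trivial. If $G$ is the trivial group, then $Y_f$ is the Gelfand--Graev module and $f_*V=V_{U,\psi}$. So some hypothesis is needed in (4).
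\end{example}

Section~\ref{sect:consequences} draws three consequences. Isobaric sum and tensor product become symmetric monoidal structures, and the commutativity constraint of the former extends the normalized intertwining operator to all representations. The diagonal gives a symmetric monoidal structure on the representations of a single linear group, with the Gelfand--Graev module as its unit. Finally, the proof gives a Jacquet--Langlands functor for every inner form of $\GL_n$.

\subsection{Abstract Automorphicity}

Now let $F$ be a global function field. In Definition~\ref{def:aut} we define a full subcategory $\Mod^\aut(G)$ of the smooth $G(\Ade)$-modules, modelled on that of \cite{Dor}. It is closed under subquotients and direct sums, it contains the compactly supported automorphic functions, and its irreducible objects are the automorphic representations.

\begin{theorem}\label{thm:global}
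For every L-homomorphism $f\colon{}^LH\to{}^LG$ between linear groups over $F$, the restricted product of the local kernels defines a colimit-preserving functor
\[
 f_*\colon\Mod^\aut(H)\to\Mod^\aut(G).
\]
These functors are compatible with identities, composition and products of groups. If $\ker(\widehat H\to\widehat G)$ is central and $\pi=\bigotimes'\pi(\phi_v)$ is automorphic, then $f_*\pi$ has a unique irreducible quotient, the automorphic representation $\bigotimes'\pi(f\phi_v)$.
\end{theorem}

Consider the coloured operad whose colours are the linear groups, and whose operations $(H_1,\dots,H_k)\to G$ are the L-homomorphisms ${}^L(\prod H_i)\to{}^LG$. The theorem says that this operad acts on the categories $\Mod^\aut(G)$. Anomalous representations are included.

\section{Relation to Earlier Work}\label{sect:earlier}

The closest work we know of is that of Farang-Hariri \cite{FH}, which builds on a conjecture of V.~Lafforgue. For a homomorphism of dual groups, she defines a bi-module over the two Iwahori--Hecke algebras as the equivariant K-theory of a fiber product of Springer resolutions. She conjectures that it realizes functoriality \cite[Conjecture~8.7]{FH}, and relates it to the theta correspondence for $(\GL_1,\GL_m)$. The bi-module $Y_u$ in our proof is hers, extended to all Bernstein components. The new statements are the composition law, the action on standard and irreducible modules, and the description in Definition~\ref{def:kernel}, which involves no choice of types.

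Kernel \emph{functions} for functoriality were proposed by L.~Lafforgue \cite{LafK}. Dat \cite{Dat} treats L-homomorphisms which should induce equivalences of blocks. On Grothendieck groups, transfer is described geometrically in \cite{ABV}. Families of standard modules go back to Emerton and Helm \cite{EH}. Theorem~\ref{thm:local}(1) is a variant of Bernstein's Paley--Wiener theorem.

Our tools are the K-theoretic realization of affine Hecke algebras \cite{KL,CG}, its filtration by nilpotent orbits (see also \cite{TX}), Spaltenstein's stratification of Springer fibers \cite{Sp}, and the arguments with idempotent ideals of K\"onig and Xi \cite{KX}. The transfer of irreducible representations is an input: we use the local Langlands correspondence \cite{LRS,HT}, and globally the theorem of L.~Lafforgue \cite{Laf}.

\begin{warning}
Dor's speculation concerns general reductive groups, and we prove nothing outside type $A$. We do not treat number fields. We also do not identify any $Y_f$ with a Weil representation, such as the one which defines the product in \cite{Dor0}.
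\end{warning}

\section{Structure of the Paper}\label{sect:structure}

Part~\ref{part:local} proves Theorem~\ref{thm:local} and its local consequences. Part~\ref{part:global} assembles the local kernels and proves Theorem~\ref{thm:global}.

\part{Local Theory}\label{part:local}

\section{Introduction}

Definition~\ref{def:kernel} makes composition associative, but it does not show that $Y_f$ has enough elements. We will produce them geometrically.

In Section~\ref{sect:models}, we describe each Bernstein component by a nilpotent cone with a Frobenius automorphism. In Sections~\ref{sect:springer} and~\ref{sect:convolution}, we attach a bi-module to each map of such cones and filter it by orbits. Section~\ref{sect:comparison} identifies the graded pieces in terms of standard modules, and Section~\ref{sect:composition} deduces the composition law. In Section~\ref{sect:PW}, we show that the geometric bi-module is all of $Y_f$.

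\section{Prerequisites}

\subsection{Representation-Theoretical Prerequisites}

\begin{recollection}[\cite{Z,Z2,Ro,JS}]\label{rec:Z}
Parameters correspond to multisegments. The module $M(\phi)$ is parabolically induced from the essentially square-integrable representations attached to the segments, taken in a suitable order. It has finite length, and its unique irreducible quotient $\pi(\phi)$ occurs once.

The constituents of $M(\phi)$ are the $\pi(\phi')$ with $\phi\le\phi'$. This order is generated by replacing two linked segments by their union and intersection. Equivalently, $\lambda=\lambda'$ and $N$ lies in the closure of the orbit of $N'$ under the centralizer of $\lambda$. In particular, $\phi\le\phi'$ implies $f\phi\le f\phi'$. Over each $\lambda$ there is a largest parameter, called \emph{generic}. It is the only one without linked segments, and the only one for which $M(\phi)$ is irreducible.

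Whittaker co-invariants commute with parabolic induction. Thus $M(\phi)$ has a unique Whittaker functional up to scalar. The resulting map $M(\phi)\to\cW(\lambda)$ is injective. Hence the socle of $M(\phi)$ is its generic constituent, which occurs once.
\end{recollection}

Write a base point of a component $\fs$ as $\bigoplus_j\tau_j^{\oplus m_j}$. Here each $\tau_j$ is an irreducible representation of the Weil group belonging to one of the factors of $G$, and those belonging to the same factor are inequivalent under unramified twists. Let $k_j$ be the number of unramified characters of $W_F$ whose twists fix $\tau_j$. We give $\tau_j|\cdot|^t$ the coordinate $q^{-k_jt}$. Then $Z_\fs$ is a tensor product of rings of symmetric Laurent polynomials, so it is factorial. Let $\cH(m,Q)$ be the Iwahori--Hecke algebra of $\GL_m$ over a local field with residue field of size $Q$.

\begin{recollection}[\cite{BK,BK2}]\label{rec:BK}
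There is an idempotent $e\in\cH(G)$ such that $V\mapsto eV$ identifies the block of $\fs$ with the modules over
\[
 e\cH(G)e\cong\bigotimes_j\cH(m_j,q^{k_j}),
\]
compatibly with parabolic induction and unramified twists. This algebra is free of rank $d^2$ over its center $Z_\fs$, where $d=\prod m_j!$. The module $eM(\lambda,0)$ corresponds to a standard unramified principal series. So it has dimension $d$, and it is generated by the line $e_0eM(\lambda,0)$, where $e_0$ is the idempotent of the trivial character of the finite Hecke algebra.
\end{recollection}

\begin{claim}\label{claim:W}
The $Z_\fs$-module $e\cW_\fs$ is projective of rank $d$. For a commutative $Z_\fs$-algebra $R$, the analogue of $\cW_\fs$ with values in $R$ is $\cW_\fs\otimes_{Z_\fs}R$. Moreover, $\cW(\lambda)\cong M(\lambda,0)$.
\end{claim}

\begin{proof}
Let $P$ be the $\fs$-component of the Gelfand--Graev right module, so that $P\otimes_GV=V_{U,\psi}$ on the block. It is flat, since this functor is exact. It is finitely generated by \cite{BH}, hence projective. Thus $Pe$ is finite and projective over $Z_\fs$. The space of $R$-valued functions in question is the smooth part of $\Hom_{Z_\fs}(P,R)$, which gives projectivity and base change.

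For general $\lambda$, the fiber of $e\cH(G)e$ is the matrix algebra $\End(eM(\lambda,0))$. Uniqueness of Whittaker functionals then shows that the rank is $d$. So the injection $M(\lambda,0)\to\cW(\lambda)$ is onto for all $\lambda$.
\end{proof}

\subsection{K-Theoretical Prerequisites}

Let $D$ be the diagonalizable group whose character group is the abstract group $\CC^\times$, and let $\delta\in D(\CC)$ be the tautological point. A homomorphism from $D$ to a complex linear algebraic group is the same as a semisimple element, the image of $\delta$. We use $\delta$ to keep track of Frobenius.

An \emph{extension} is a group $\Gamma$ with a surjection to $D$, pulled back from a surjection of linear algebraic groups. Morphisms of extensions are taken over $D$. For a $\Gamma$-variety $X$, let $K_*^\Gamma(X)$ be the K-theory of equivariant coherent sheaves, tensored with $\CC$. It is a module over $\cO(D)=K_0^D(\mathrm{pt})$. We denote its localization at $\delta$ by $\bK^\Gamma_*(X)$, and put
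\[
 h^\Gamma(X)=K_0^\Gamma(X)\otimes_{\cO(D),\delta}\CC.
\]
The localization sequence, homotopy invariance and the induction isomorphism \cite{Th} hold by passing to the limit over algebraic quotients. We need three further facts.

\begin{enumerate}
\item[(K1)] If $X$ maps to a finite $D$-set without fixed points, then $\bK_*^\Gamma(X)=0$. Indeed, over an orbit $D/D'$, a non-trivial character $\chi$ of $D/D'$ acts as the identity, while $\chi(\delta)\ne1$. For the same reason, a sheaf whose summands are permuted by $D$ without fixed points has class zero in $h^\Gamma$.

\item[(K2)] For an extension $S$, d\'evissage shows that $\bK_*^S(\mathrm{pt})$ is generated by $\bK_0^S(\mathrm{pt})$ over $K_*(\CC)$. The characters of $D$ permute the irreducible representations of $S$ with finite stabilizers, so $\bK_0^S(\mathrm{pt})$ is flat over $\cO(D)$. Taking characters identifies $h^S(\mathrm{pt})$ with the ring of class functions on the fiber over $\delta$ of the reductive quotient of $S$.

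\item[(K3)] Suppose that $X$ has a finite filtration by closed invariant subsets. Suppose that $\bK_*^\Gamma$ of each stratum is free on classes of degree $0$ over some $\bK_*^S(\mathrm{pt})$. Then $h^\Gamma(X)$ has a filtration whose graded pieces are the groups $h^\Gamma$ of the strata. Indeed, classes of degree $0$ extend from open subsets, so by (K2) the boundary maps vanish. By flatness, the resulting short exact sequences survive specialization at $\delta$.
\end{enumerate}

\section{Models}\label{sect:models}

\begin{definition}
A \emph{model} is given by finitely many triples $(m_j,k_j,\kappa_j)$, where $m_j,k_j\ge1$ are integers and $\kappa_j\in\{q,q^2,\dots\}$. We put
\[
 J=\prod_j\GL_{m_j}(\CC)^{k_j},\qquad\Gamma=J\rtimes D,\qquad Q_j=\kappa_j^{k_j},
\]
where $\delta$ permutes each set of $k_j$ factors cyclically. The group $\Gamma$ acts on the nilpotent cone $\cN$ of $J$, with $\delta$ acting by this permutation followed by multiplication by the $\kappa_j$.

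A \emph{morphism} $u\colon(\Gamma',\cN')\to(\Gamma,\cN)$ is a morphism of extensions, together with an equivariant morphism of varieties $\cN'\to\cN$.
\end{definition}

Let $\cB$ be the flag variety of $J$, let $\tN\subseteq\cB\times\cN$ be the Springer resolution, and let $\cB_N$ be its fiber over $N$. Call $N$ \emph{stable} if its stabilizer $S_N\subseteq\Gamma$ surjects onto $D$. In this case, put $R_N=h^{S_N}(\mathrm{pt})$. Put $Z=R_0$.

The points $\phi$ of $R_N$ are the semisimple classes in $S_N$ over $\delta$. Multiplying the $k_j$ components around each cycle identifies them with multisegments. Here a segment is a geometric progression in $\CC^\times$ of ratio $Q_j$, and the lengths are given by the Jordan type of $N$. Thus $R_N$ is a ring of Laurent polynomials in one variable for each segment, symmetric in those with the same $j$ and the same length. It is a regular domain. The map $Z\to R_N$ sends $\phi$ to its underlying multiset $\lambda$.

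\begin{construction}\label{const:model}
We attach a model to a component $\fs$ of a linear group. Let $I\subseteq W_F$ be the inertia group, and fix a geometric Frobenius element. Semisimple parameters and L-homomorphisms extend uniquely from $W_F$ to $I\rtimes D$, with Frobenius corresponding to $\delta$.

Let $\rho$ be the restriction to $I$ of the base point of $\fs$. Let $\Gamma$ be the group of all $x\in\widehat G\rtimes D$ such that $x\rho(i)x^{-1}=\rho(\bar xi\bar x^{-1})$ for $i\in I$, where $\bar x$ is the image in $D$. It acts on the nilpotent elements centralizing $\rho$ by $|\bar x|^{-1}\Ad(x)$. By Clifford theory and Shapiro's lemma, the centralizer of $\rho$ is $\prod\GL_{m_j}^{k_j}$, and the base point splits $\Gamma\to D$ by cyclic permutations. So this is the model with data $(m_j,k_j,q)$. We have $Z=Z_\fs$, and the parameters in $\fs$ are the points of the $R_N$, as $N$ runs over the stable orbits.

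After conjugation by $\widehat G$, an L-homomorphism $f$ carries the $\rho$ of $\fs$ to that of $f\fs$. Then $(f,df)$ is a morphism of models. Conjugation does not change $Y_f$. The composite of morphisms obtained in this way from $f$ and $g$ is obtained in the same way from $gf$.
\end{construction}

\section{Springer Fibers}\label{sect:springer}

The goal of this section is a K\"unneth formula for the varieties $\cB_N$.

\begin{definition}
A $\Gamma$-variety $B$ is \emph{split}, with \emph{basis} $b_1,\dots,b_r\in K_0^\Gamma(B)$, if
\[
 \bK_*^{\Gamma'}(X)^{\oplus r}\to\bK_*^{\Gamma'}(B\times X),\qquad(x_i)\mapsto\sum b_i\boxtimes x_i
\]
is bijective for every morphism of extensions $\Gamma'\to\Gamma$ and every $\Gamma'$-variety $X$.
\end{definition}

\begin{proposition}\label{prop:split}
If $N$ is stable, then the $S_N$-varieties $\cB_N$ and $\cB$ are split. Some basis of $\cB_N$ pushes forward to a part of a basis of $\cB$.
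\end{proposition}

\begin{lemma}\label{lemma:split}
\begin{enumerate}
\item If a closed subvariety of $B$ and its complement are split, then so is $B$.
\item A torsor under a vector bundle over a split variety is split.
\item If $\Gamma$ acts linearly on $\bigoplus V_a$, permuting the summands through $D$, then $\prod\mathbb P(V_a)$ is split.
\item Let $S\subseteq\Gamma$ be extensions. If $\Gamma/S$ is $\Gamma$-split and $B$ is $S$-split, then $\Gamma\times^SB$ is split, with the product basis.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), extend the basis of the open part to $B$. This breaks the localization sequence into short exact sequences. Item (2) is homotopy invariance.

For (3), consider the line bundles $\cO(n)$ with $0\le n_a<\dim V_a$. They are semi-orthogonal when ordered by $\sum n_a$, with no morphisms between distinct $n$ of equal sum. They generate, by the product of the Beilinson resolutions of the diagonals, which is equivariant. So the K-theory of $\prod\mathbb P(V_a)\times X$ is the sum of the groups $K_*^{\Gamma'}(o\times X)$ over the $D$-orbits $o$ of multi-indices. By (K1), only the fixed multi-indices survive localization.

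For (4), put $\Gamma_1=\Gamma'\times_DS$ and $X_1=\ker(\Gamma\to D)\times X$, where $\Gamma_1$ acts on the first factor by left and right translation. Then
\[
 \bK_*^{\Gamma'}((\Gamma\times^SB)\times X)=\bK_*^{\Gamma_1}(B\times X_1),\qquad
 \bK_*^{\Gamma_1}(X_1)=\bK_*^{\Gamma'}(\Gamma/S\times X).
\]
Apply the two hypotheses in turn.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
Write $J=\prod\GL(E_a)$ and $N=(N_a)$, where $a$ runs over a finite $D$-set. We prove the statement for the group $S$ of all pairs $(g,d)$, where $d\in D$ and $g$ is a family of isomorphisms $E_a\to E_{da}$ carrying $N_a$ to a non-zero multiple of $N_{da}$. This suffices, since $S_N$ maps to $S$. We use induction on $\sum\dim E_a$, discarding the spaces which are zero.

Put $E_{a,-1}=E_a$, and $E_{a,i}=\ker N_a\cap\operatorname{im}N_a^i$ for $i\ge0$. Stratify $\cB$ according to which of the sets
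\[
 \Omega_n=\prod_a\bigl(\mathbb P(E_{a,n_a})\setminus\mathbb P(E_{a,n_a+1})\bigr)
\]
contains the tuple $\ell$ of first lines of the flags. By (K1), we may ignore the $n$ which are not fixed by $D$. For the others, $\Omega_n$ is a torsor under a vector bundle over $\prod\mathbb P(E_{a,n_a}/E_{a,n_a+1})$, so it is split.

Suppose that all $n_a\ge0$. Then the centralizer of $N$ acts transitively on $\Omega_n$. The parts of $\cB_N\subseteq\cB$ lying over $\Omega_n$ are
\[
 S\times^{S_\ell}\overline\cB_{\overline N}\subseteq S\times^{S_\ell}\overline\cB,
\]
where $S_\ell$ is the stabilizer of $\ell$ and the bars refer to the spaces $E_a/\ell_a$. By induction and Lemma~\ref{lemma:split}(4), they are split, with compatible bases.

Suppose that some $n_a=-1$. Then $\cB_N$ does not meet the stratum. The stratum itself is split by the same argument, applied to the larger group preserving the filtrations $E_{a,\bullet}$. We conclude by Lemma~\ref{lemma:split}(1).
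\end{proof}

Put $\Delta_N=h^{S_N}(\cB_N)$. By the proposition, this is a finite free $R_N$-module, and push-forward
\[
 \iota\colon\Delta_N\to h^{S_N}(\cB)=\Delta_0\otimes_ZR_N
\]
is injective with free cokernel. Thus the fiber $\Delta_\phi$ of $\Delta_N$ at a point $\phi$ is a subspace of the fiber $\Delta_\lambda$ of $\Delta_0$.

\section{Convolution}\label{sect:convolution}

Let $u\colon(\Gamma',\cN')\to(\Gamma,\cN)$ be a morphism of models. Primes refer to the source, except that $S_N$, $R_N$, $\cB_N$ and $\Delta_N$ refer to whichever model contains $N$.

\begin{construction}
Following \cite{FH}, put
\[
 Y_u=h^{\Gamma'}(\tN\times_\cN\tN'),\qquad A=Y_\id=h^\Gamma(\tN\times_\cN\tN).
\]
Given a morphism of extensions $S\to\Gamma'$ and an $S$-variety $X$ over $\cN'$, we have the convolution
\[
 *\colon Y_u\otimes h^S(\tN'\times_{\cN'}X)\to h^S(\tN\times_\cN X).
\]
It is the derived tensor product over the smooth variety $\tN'$, followed by proper push-forward \cite[\S5.2]{CG}. It is associative, and commutes with restriction and induction of groups. In the variable $X$, it commutes with closed push-forward, open restriction, derived fibers and exterior products. There is a mirror image convolution on the right.
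\end{construction}

So $A$ is a $Z$-algebra, $Y_u$ is an $(A,A')$-bi-module, and $\Delta_N$ is a left module. We write $\Delta_N^r$ for the same space with its right action. For $y\in Y_u$, define
\[
 T_y\colon\Delta'_0\to\Delta_0\otimes_ZZ',\qquad T_y(\eta)=\iota(y*\eta).
\]

\begin{claim}\label{claim:special}
For a stable $N\in\cN'$ and $\eta\in\Delta_N$, we have $T_y(\iota\eta)=\iota(y*\eta)$.
\end{claim}

\begin{proof}
Map the affine line $X$ to $\cN'$ by $t\mapsto tN$, with $S_N$ acting trivially on $X$. The class $\eta\boxtimes\cO_X$ lives on $\cB_N\times X\subseteq\tN'\times_{\cN'}X$. Its derived fibers at $1$ and $0$ are $\eta$ and $\iota\eta$. Convolve it with $y$ and push forward to $\cB\times X$. The derived fibers of the result at $1$ and $0$ are the two sides. They agree by homotopy invariance.
\end{proof}

Taking $u=\id$, we see that $\iota$ is $A$-linear. It also follows that $y\mapsto T_y$ turns convolution into composition.

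For each model, fix a total order $\prec$ on the $\Gamma$-orbits in $\cN$ which refines the closure order, with $0$ first. Let $Y_{\preceq N}$ and $Y_{\prec N}$ be the groups $h^{\Gamma'}$ of the parts of $\tN\times_\cN\tN'$ lying over the corresponding closed subsets of $\cN'$.

\begin{proposition}\label{prop:filtration}
The $Y_{\preceq N}$ form a filtration of $Y_u$ by sub-bi-modules. Only stable orbits contribute, and for these
\[
 Y_{\preceq N}/Y_{\prec N}\cong\Delta_{uN}\otimes_{R_{uN}}\Delta_N^r.
\]
There is an $R_N$-bi-linear pairing $\langle\ ,\ \rangle\colon\Delta_N^r\times\Delta_N\to R_N$, independent of $u$, such that $Y_{\preceq N}$ acts on $\Delta_N$ through this quotient by
\begin{equation}\label{eq:action}
 (\zeta\otimes\xi)*\eta=\zeta\otimes\langle\xi,\eta\rangle\in\Delta_{uN}\otimes_{R_{uN}}R_N.
\end{equation}
\end{proposition}

\begin{proof}
An unstable orbit maps to its set of connected components, which has no $D$-fixed point. So (K1) applies to it. The stratum over a stable orbit $O$ is $\Gamma'\times^{S_N}(\cB_{uN}\times\cB_N)$. Proposition~\ref{prop:split} and (K3) give the filtration and its graded pieces.

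To define the pairing, extend $\xi$ equivariantly to the preimage of $O$ in $\tN'$. Take its derived tensor product with $\eta$ over $\tN'$, which is a class on $\cB_N$, and take the Euler characteristic. Since $\eta$ is supported over $N$, the convolution $y*\eta$ depends only on the restriction of $y\in Y_{\preceq N}$ to the stratum over $O$. The extension of $\zeta$ is flat over $O$, so it factors out of the convolution. This gives \eqref{eq:action}.
\end{proof}

For $u=\id$ we obtain ideals $A_{\preceq N}\subseteq A$. By associativity, the pairing is $A$-balanced, and the right action of $A_{\preceq N}$ on $\Delta_N^r$ is $\xi\cdot(\eta\otimes\xi')=\langle\xi,\eta\rangle\xi'$.

\section{Comparison With Representations}\label{sect:comparison}

\begin{recollection}[{\cite[\S3]{KL}, \cite[Theorem~7.2.5]{CG}}]\label{rec:KL}
Let $\Gm$ scale the nilpotent cone of $\GL_m$. The $\GL_m\times\Gm$-equivariant K-group of the Steinberg variety, specialized at $Q\in\Gm$, is isomorphic to $\cH(m,Q)$. The representation ring of $\GL_m$ becomes the center. The K-group of the flag variety becomes the polynomial module, which is induced from a character of the finite Hecke algebra.

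Conventions play no role here. There is an isomorphism $\cH(m,Q)\cong\cH(m,Q^{-1})$, and an automorphism exchanging the trivial and sign characters, both fixing the center. So we may take the polynomial module to be $\cH(m,Q)e_0$. Rescaling or inverting all the variables of the center is induced by an automorphism fixing $e_0$.
\end{recollection}

\begin{proposition}\label{prop:hecke}
There is an isomorphism of $Z$-algebras $A\cong\bigotimes_j\cH(m_j,Q_j)$, under which $\Delta_0\cong Ae_0$.
\end{proposition}

\begin{proof}
We write the proof for one triple $(m,k,\kappa)$; for several, take exterior products throughout. If $\mathcal F$ is a $\GL_m\times\Gm$-equivariant sheaf on $X$, then $\mathcal F^{\boxtimes k}$ is $\Gamma$-equivariant on $X^k$, with $\delta$ acting by the cyclic permutation and by $\kappa\in\Gm$. Let $\mathrm{Nm}(\mathcal F)$ be its class in $h^\Gamma(X^k)$. By (K1), mixed terms have class zero, so $\mathrm{Nm}$ is additive in short exact sequences. It sends the standard character of $\Gm$ to $\kappa^k=Q$.

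Let $C$ be a bounded complex. Again by (K1), the only terms of the cohomology of $C^{\boxtimes k}$ which contribute to its class are the $H^i(C)^{\boxtimes k}$. The degree contributes the sign $(-1)^{ik}$, and the cyclic permutation contributes $(-1)^{i(k-1)}$. So the class is $\sum(-1)^i\mathrm{Nm}(H^iC)$. By the K\"unneth formula for sheaves, $\mathrm{Nm}$ therefore commutes with convolution. We obtain compatible maps $\cH(m,Q)\to A$ and $\cH(m,Q)e_0\to\Delta_0$.

For the diagonal torus $T$, both $K_0^T(\mathrm{pt})$ and $h^{T^k\rtimes D}(\mathrm{pt})$ are the Laurent polynomials in $m$ variables, and $\mathrm{Nm}$ identifies them. So the second map is bijective. For the first, stratify $\tN\times_\cN\tN$ by the relative position of the two flags, which is a $k$-tuple of permutations. Non-constant tuples contribute nothing, by (K1). The other strata are iterated affine bundles over $\cB$, so $\mathrm{Nm}$ is bijective on each. We conclude by (K3).
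\end{proof}

Let $\rad\Delta_\phi\subseteq\Delta_\phi$ be the kernel of the pairing at a point $\phi$ of $R_N$.

\begin{proposition}\label{prop:simple}
The pairing is non-zero at every $\phi$. The quotients $L_\phi=\Delta_\phi/\rad\Delta_\phi$ are the simple $A$-modules, without repetition. If $\phi$ is a point of $R_N$, then $N$ is the first orbit with $A_{\preceq N}L_\phi\neq0$, and all constituents of $\rad\Delta_\phi$ belong to later orbits.
\end{proposition}

\begin{proof}
By \eqref{eq:action}, the ideal $A_{\preceq N}$ kills the sub-module $\rad\Delta_\phi$, and $A_{\preceq N}\eta=\Delta_\phi$ for any $\eta$ outside it. So $L_\phi$ is simple or zero.

Let $L$ be simple, and let $N$ be the first orbit with $A_{\preceq N}L\ne0$. Then $L$ is a quotient of $\Delta_N\otimes_{R_N}(\Delta_N^r\otimes_AL)$. The second factor is finite-dimensional, so $L$ is a constituent of some fiber $\Delta_\phi$ of $\Delta_N$. It is not killed by $A_{\preceq N}$, so $L=L_\phi$.

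By Proposition~\ref{prop:hecke} and Recollection~\ref{rec:Z}, the number of simple modules with central character $\lambda$ equals the number of multisegments $\phi$ over $\lambda$. So all the $L_\phi$ are non-zero and distinct.
\end{proof}

\begin{proposition}\label{prop:whittaker}
Let $\fs$ be a component with $e\cH(G)e\cong\bigotimes\cH(m_j,Q_j)\cong A$ as above. There is an isomorphism of $A$-modules $\Delta_0\cong e\cW_\fs$ which identifies each $\Delta_\phi$ with $e\cW(\phi)$. Moreover, the Whittaker model of the representation induced from the segments of $\phi$ in any order is contained in $\cW(\phi)$.
\end{proposition}

\begin{proof}
The $Z$-module $\Hom_A(\Delta_0,e\cW_\fs)=e_0e\cW_\fs$ is projective of rank one, hence free. By Recollection~\ref{rec:BK} and Claim~\ref{claim:W}, a generator is surjective on every fiber. Both sides have rank $d$, so it is an isomorphism.

If $\phi$ is generic, no parameter over $\lambda$ belongs to a later orbit. So $\Delta_\phi$ is simple, by Proposition~\ref{prop:simple}. It is therefore the socle $e\cW(\phi)$ of $\Delta_\lambda=e\cW(\lambda)$.

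In general, order the segments of $\phi$, and let $\TT$ be the torus of their independent unramified twists. The Whittaker co-invariants of the induced family $\mathcal I$ are free of rank one over $\cO(\TT)$. This gives a map $e\mathcal I\to\Delta_0\otimes_Z\cO(\TT)$ whose fibers are the Whittaker maps. It lands in the sub-bundle $\Delta_N\otimes_{R_N}\cO(\TT)$ over the dense set of generic parameters, and hence everywhere. In particular, $e\cW(\phi)\subseteq\Delta_\phi$. The dimensions of $eM(\phi)$ and $\Delta_\phi$ do not change under twisting the segments, and they agree at generic parameters. So equality holds.
\end{proof}

Every model admits such a component: take the Iwahori component of a product of general linear groups over unramified extensions of $F$. So Recollection~\ref{rec:Z} applies to the modules $\Delta_\phi$ of any model.

\section{Composition}\label{sect:composition}

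\begin{lemma}\label{lemma:orth}
The pairing induces $\Delta_N^r\otimes_A^L\Delta_N\cong R_N$. For distinct stable orbits, $\Delta_N^r\otimes_A^L\Delta_{N'}=0$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:simple} we can write $\sum\langle\xi_i,\eta_i\rangle=1$. Put $\overline A=A/A_{\prec N}$, and let $\fa=\Delta_N\otimes_{R_N}\Delta_N^r\subseteq\overline A$. The identity
\[
 \eta=\sum_i(\eta\otimes\xi_i)\eta_i
\]
shows that $\Delta_N$ is projective over $\overline A$ and that $\fa\Delta_N=\Delta_N$. The same holds for $\Delta_N^r$. The identity also gives $\xi\otimes\eta=\langle\xi,\eta\rangle\sum\xi_i\otimes\eta_i$ in $\Delta_N^r\otimes_A\Delta_N$, so this module is $R_N$.

It follows that $\fa$ is an idempotent ideal, projective on either side. So $\overline A/\fa\otimes^L_{\overline A}\overline A/\fa=\overline A/\fa$, and $\Tor$ between $\overline A/\fa$-modules is the same over either ring. By induction on $N$, $\Tor$ between $\overline A$-modules is the same over $A$ and over $\overline A$. This proves the vanishing of higher $\Tor$ for $N\preceq N'$. If $N\prec N'$, then $\Delta_N^r=\Delta_N^r\fa$ and $\fa\Delta_{N'}=0$, so the tensor product vanishes as well. The case $N'\prec N$ is symmetric.
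\end{proof}

\begin{theorem}\label{thm:composition}
Let $u$ and $v$ be composable morphisms of models, and let $N$ be a stable element of the source of $u$. Convolution gives isomorphisms
\[
 Y_u\otimes^L_{A'}\Delta_N\cong\Delta_{uN}\otimes_{R_{uN}}R_N,\qquad Y_v\otimes_A^LY_u\cong Y_{vu}.
\]
In particular, $Y_u\otimes^L_{A'}\Delta_\phi\cong\Delta_{u\phi}$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lemma:orth}, only the graded piece of $Y_u$ indexed by $N$ contributes to the first tensor product. On that piece, convolution is an isomorphism by \eqref{eq:action} and the same lemma. Since $\Delta_N$ and the right-hand side are free over $R_N$, we may tensor with any $R_N$-module. This gives the last assertion.

Apply this to $v$, the element $uN$ and the $R_{uN}$-module $\Delta_N^r$. We get
\[
 Y_v\otimes_A^L(\Delta_{uN}\otimes_{R_{uN}}\Delta_N^r)\cong\Delta_{vuN}\otimes_{R_{vuN}}\Delta_N^r.
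\]
Convolution $Y_v\otimes Y_u\to Y_{vu}$ respects the filtrations by the orbits in $\cN'$, and these are the maps it induces on the graded pieces.
\end{proof}

\section{The Paley--Wiener Theorem}\label{sect:PW}

It remains to identify $Y_u$ with the space of Definition~\ref{def:kernel}.

\begin{theorem}\label{thm:PW}
The map $y\mapsto T_y$ is a bijection from $Y_u$ onto the set of $Z'$-linear maps $T\colon\Delta'_0\to\Delta_0\otimes_ZZ'$ such that $T_\lambda(\Delta_\phi)\subseteq\Delta_{u\phi}$ for all $\phi$.
\end{theorem}

The pairing defines a map $\beta\colon\Delta_N^r\to\Hom_{R_N}(\Delta_N,R_N)$ between free modules of the same rank. It is invertible exactly at the generic parameters, so it is injective. We will deduce the theorem from the following description of its image.

\begin{lemma}\label{lemma:wall}
Let $\xi\colon\Delta_N\to R_N$ be $R_N$-linear. If $\xi$ kills the socle of $\Delta_\phi$ whenever $\Delta_\phi$ is reducible, then $\xi$ lies in the image of $\beta$.
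\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:PW}]
By Claim~\ref{claim:special}, each $T_y$ satisfies the condition. Conversely, suppose that $T$ satisfies it. Since $R_N$ is reduced and $\iota$ has free cokernel, $T$ restricts to maps
\[
 T_N\colon\Delta_N\to\Delta_{uN}\otimes_{R_{uN}}R_N.
\]
If $y\in Y_{\preceq N}$, then $(T_y)_{N'}=0$ for $N\prec N'$, and $(T_y)_N$ is the image of the class of $y$ under $1\otimes\beta$. Since $\beta$ is injective, so is $y\mapsto T_y$.

Let $T\ne0$, and let $N$ be the last orbit with $T_N\ne0$. If a fiber $\Delta_\phi$ of $\Delta_N$ is reducible, its socle is $\Delta_{\phi'}$, where $\phi'$ is the generic parameter over $\lambda$. This parameter belongs to a later orbit, so $T_\lambda$ kills the socle. Applying Lemma~\ref{lemma:wall} to the coordinates of $T_N$, we find $y\in Y_{\preceq N}$ with $(T_y)_N=T_N$. Now $T-T_y$ vanishes at $N$ and at all later orbits, and we conclude by induction.
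\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:wall}]
Since $R_N$ is normal, it suffices to show that the rational section $\beta^{-1}\xi$ has no pole along any component of the divisor $\det\beta=0$.

At a very general point $\phi$ of such a component, two segments $\sigma_1,\sigma_2$ are linked, and every other segment lies in its own coset of $Q_j^{\mathbb Z}$. By Recollection~\ref{rec:Z}, $\Delta_\phi$ has length two. So $\rad\Delta_\phi$ is the socle $L_{\phi'}$, where $\phi'$ has $\sigma_1\cup\sigma_2$ and $\sigma_1\cap\sigma_2$ in place of $\sigma_1$ and $\sigma_2$. Let $N'$ be the orbit of $\phi'$.

Restrict to the formal curve through $\phi$ obtained by multiplying $\sigma_1$ by $e^\epsilon$. It is not contained in the divisor, and it is enough to show that $\beta^{-1}\xi$ has no pole on it. By hypothesis, $\xi$ lies in the image of $\beta$ modulo $\epsilon$. So we only need to prove that $\epsilon$ kills the cokernel of $\beta$ over $\CC[[\epsilon]]$. By the theory of elementary divisors, this amounts to showing that $\epsilon$ kills the kernel
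\[
 V\subseteq\Delta_N\otimes_{R_N}\CC[\epsilon]/(\epsilon^2)
\]
of the pairing.

The $A$-module $V$ is killed by $A_{\preceq N}$, so all of its constituents are isomorphic to $L_{\phi'}$. The ideal $A_{\prec N'}$ is idempotent, by the proof of Lemma~\ref{lemma:orth}. It kills $L_{\phi'}$, and hence $V$. Also, $V=A_{\preceq N'}V$. So $V$ is a quotient of $\Delta_{N'}\otimes_{R_{N'}}P$, where $P=\Delta_{N'}^r\otimes_AV$. By Lemma~\ref{lemma:orth}, the $R_{N'}$-module $P$ is supported at $\phi'$. Like $V$, it is killed by $\fm_\lambda^2$, where $\fm_\lambda\subseteq Z$ is the ideal of $\lambda$.

Twisting a segment $\sigma$ defines a tangent vector to $\operatorname{Spec}Z$ at $\lambda$. Its value on the $n$-th power sum is $n\sum_{x\in\sigma}x^n$. Such vectors therefore satisfy the same linear relations as the indicator functions of the segments. The indicator functions of $\sigma_1$ and of the non-empty segments of $\phi'$ are linearly independent.

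The twists of the segments of $\phi'$ span the tangent space of $\operatorname{Spec}R_{N'}$, since these segments are distinct. It follows first that $Z\to R_{N'}$ is unramified at $\phi'$, and hence that $\fm_{\phi'}^2P=0$. It follows second that some $z\in\fm_\lambda$ maps into $\fm_{\phi'}^2$ and has a non-zero derivative along our curve. This element kills $P$, and therefore $V$. But it acts on $V$ as a non-zero multiple of $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Fix a component $\fs$ of $H$, and let $u$ be the morphism of Construction~\ref{const:model}. Let $e'$ and $e$ be the idempotents of $\fs$ and $f\fs$. The bi-module $Y_{f,\fs}$ lies in these two blocks. Proposition~\ref{prop:whittaker} and Theorem~\ref{thm:PW} identify $eY_{f,\fs}e'$ with $Y_u$. By Claim~\ref{claim:special}, composition and evaluation correspond to convolution. The case $u=\id$ gives (1), and Theorem~\ref{thm:composition} gives (2) and (3).

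For (4), let $c(\phi)=\operatorname{tr}(x^2)$, where $x$ is the neutral element of an $\mathfrak{sl}_2$-triple through $N$ and the trace is taken in the standard representation of the dual group. A Jordan block of size $\ell$ contributes $(\ell^3-\ell)/3$. So if $\phi<\phi'$, the contribution of each simple factor weakly increases, and at least one increases strictly. By the hypothesis on $f$, the trace form of $\widehat G$ pulls back to a positive multiple of the trace form on each simple factor of $\widehat H$. Hence $c(f\phi)<c(f\phi')$.

Let $V$ be the maximal sub-module of $\cW(\phi)$. We have an exact sequence
\[
 f_*V\to\cW(f\phi)\to f_*\pi(\phi)\to0.
\]
By right exactness, each constituent of $f_*V$ is a constituent of $\cW(f\phi')$ for some $\phi'>\phi$. Its invariant $c$ therefore exceeds $c(f\phi)$. So $\pi(f\phi)$ does not occur in $f_*V$, and $f_*\pi(\phi)$ is a non-zero quotient of the standard module $\cW(f\phi)$.
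\end{proof}

\section{Corollaries}\label{sect:consequences}

Kernels are compatible with products of groups:
\begin{equation}\label{eq:product}
 Y_{f\times f'}=Y_f\otimes Y_{f'}.
\end{equation}
Indeed, write an element of the left-hand side as $\sum T_i\otimes T'_i$ with the $T'_i$ linearly independent. The conditions at the parameters $(\phi,(\lambda',0))$ force $T_i\in Y_f$. The same argument applies to the second factor.

\begin{corollary}
The direct sum and the tensor product of representations of dual groups define symmetric monoidal structures on the collection of categories $\Mod(\GL_n(F))$, $n\ge0$.

Let $f$ be the embedding dual to the Levi subgroup of a standard parabolic $P\subseteq\GL_n$. There is a natural map $i_PV\to f_*V$ from the normalized parabolic induction. It is an isomorphism if $V$ has finite length, its constituents lie over $\lambda=(\lambda_1,\dots,\lambda_r)$, and $\lambda_i$ and $\lambda_j|\cdot|$ have no common constituent for $i\ne j$.
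\end{corollary}

\begin{proof}
The two operations are unital, associative and commutative on parameters. The kernels depend only on the maps of parameters. So Theorem~\ref{thm:local} and \eqref{eq:product} supply the constraints. They are coherent, because they are all given by composition of maps.

Evaluation at $1$ is a $Z_\fs$-valued Whittaker functional on $\cW_\fs$. It induces one on $i_P\cW_\fs$, and hence a map $i_P\cW_\fs\to\cW_{f\fs}\otimes_{Z_{f\fs}}Z_\fs$. By Proposition~\ref{prop:whittaker}, this map carries $i_P\cW(\phi)$ into $\cW(f\phi)$. It therefore defines a map from the bi-module representing $i_P$ to $Y_f$.

Under the hypothesis on $\lambda$, segments from different factors are unlinked, so $i_P\cW(\phi)\to\cW(f\phi)$ is an isomorphism. The standard modules over $\lambda$ generate all the $\pi(\phi)$ over $\lambda$ in the derived category. So Theorem~\ref{thm:local}(3) finishes the proof.
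\end{proof}

On such standard modules, the commutativity constraint of the direct sum is the intertwining operator normalized by Whittaker functionals. On $f_*$ it is defined and invertible for all representations. This should be compared with the treatment of $\GL(2)$ without analytic continuation in \cite{Dor}.

\begin{corollary}\label{cor:diag}
Let $Y_{\mathrm{diag}}$ be the kernel of the diagonal ${}^LG\to{}^L(G\times G)$. Then
\[
 (V,V')\mapsto(V\otimes V')\otimes_{G\times G}Y_{\mathrm{diag}}
\]
is a symmetric monoidal structure on smooth right $G$-modules, whose unit is the Gelfand--Graev module.
\end{corollary}

\begin{proof}
The diagonal is co-associative and co-commutative, and its co-unit is the map to the trivial group. Apply Theorem~\ref{thm:local} and \eqref{eq:product}.
\end{proof}

\begin{corollary}
Let $G'$ be an inner form of $G=\GL_n(F)$. There is a colimit-preserving functor $\Mod(G')\to\Mod(G)$ which sends each standard module to the standard module with the same Langlands parameter. The image of an irreducible representation has a unique irreducible quotient, which has the same parameter. Moreover, right $G'$-modules form a module category over the monoidal category of Corollary~\ref{cor:diag}.
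\end{corollary}

\begin{proof}
We use the following facts from \cite{DKV,SS}. A cuspidal representation of a factor of a Levi subgroup of $G'$ has a parameter of the form $\tau\otimes\mathrm{Sp}_s$. A segment of length $\ell$ built from it has the parameter of a segment of length $s\ell$ built from $\tau$. The first assertion of Recollection~\ref{rec:BK} holds for $G'$, with $q^{k_js_j}$ in place of $q^{k_j}$. Thus a block of $G'$ is described by the model $(m_j,k_j,q^{s_j})$, and its standard modules are the $\Delta_\phi$.

We map this model to the model $(m_js_j,k_j,q)$ of the corresponding block of $G$. On each factor $\CC^m\otimes\CC^s$, the map is
\[
 g\mapsto g\otimes1,\qquad
 \delta\mapsto\bigl(1\otimes\operatorname{diag}(q^{\frac{s-1}2},q^{\frac{s-3}2},\dots,q^{\frac{1-s}2})\bigr)\delta,
\]
\[
 N\mapsto N\otimes e_{1,s}+\sum_{i<s}1\otimes e_{i+1,i},
\]
where the $e_{i,j}$ are matrix units. It is equivariant, since the image of $\delta$ fixes $e_{i+1,i}$ and multiplies $e_{1,s}$ by $q^s$. It multiplies the length of each segment by $s$ and keeps its center. So it induces the inclusion of the parameters of $G'$ into those of $G$.

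Theorem~\ref{thm:composition} gives the first assertion, and the proof of Theorem~\ref{thm:local}(4) gives the second. The action in the third is given by the kernel of the graph of this morphism, as in Corollary~\ref{cor:diag}.
\end{proof}

Unlike $f_*$, this functor has been defined using a choice of types.

\part{Global Theory}\label{part:global}

\section{Introduction}

In this part, $F$ is a global function field with ring of adeles $\Ade$. L-groups are formed using a sufficiently large finite Galois group, and L-homomorphisms are algebraic. We first define $f_*$ on all smooth representations of $H(\Ade)$, and then show that it preserves abstract automorphicity.

\section{Globalization}

Fix Whittaker characters at all places, unramified almost everywhere. Let $v$ be a place where all the data are unramified. For the unramified component $\fs$, the spherical vectors of $\cW_\fs$ form a free $Z_\fs$-module on a function $w^\circ$ with $w^\circ(1)=1$ \cite{Sh}.

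Let $y_v$ be the map which projects onto the spherical vectors for $H_v$ and sends $w_H^\circ$ to $w_G^\circ$. If $N\ne0$, then $\cW(\lambda,N)$ has no spherical vectors. So $y_v\in Y_{f_v}$, and it generates the bi-spherical part of $Y_{f_v}$ over $Z_\fs$. These elements are compatible with composition, and for $f=\id$ they are the spherical idempotents. We put
\[
 Y_f={\bigotimes_v}'(Y_{f_v},y_v),\qquad f_*V=Y_f\otimes_{H(\Ade)}V.
\]
Tensor products commute with filtered colimits. So Theorem~\ref{thm:local}(1),(2) and \eqref{eq:product} show that these functors are compatible with identities, composition and products.

\section{Functoriality and Automorphicity}

Fix a prime $\ell$ different from the characteristic, and an isomorphism $\overline{\mathbb Q}_\ell\cong\CC$. A \emph{global parameter} $\sigma$ is a semisimple $\ell$-adic parameter of $W_F$, unramified almost everywhere. It has Frobenius-semisimple local parameters $\sigma_v$.

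\begin{recollection}\label{rec:global}
By \cite[VI.9 and VII.5]{Laf}, global parameters correspond to conjugacy classes of cuspidal representations of Levi subgroups, compatibly with the local correspondence at all places. By \cite[Proposition~2]{Lan}, the automorphic representations are the irreducible subquotients of the representations induced from these. Since cuspidal representations are generic, Recollection~\ref{rec:Z} gives the following criterion. An irreducible representation $\bigotimes'\pi(\phi_v)$ is automorphic if and only if there is a $\sigma$ with $\sigma_v\le\phi_v$ for all $v$.
\end{recollection}

A \emph{component} $c$ is a class of global parameters under twisting the irreducible summands by characters $x^{\deg}$. It has the form $\{\sigma x^{\deg}:x\in\TT\}$, for a torus $\TT$ centralizing $\sigma$. Conversely, any set of this form lies in one component, as one sees by decomposing $\sigma$ under $\TT$. So $f$ maps $c$ into a single component $fc$.

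Let $\cZ_G$ be the tensor product of the local Bernstein centers. Evaluation at the local parameters gives a map $\cZ_G\to\cO(\TT)$. Denote its kernel by $\fp_c$ and its image by $Z_c$. The ring $\cO(\TT)$ is already finite over the center at one place. So $Z_c$ is finitely generated, and each of its maximal ideals comes from a parameter in $c$. By the Chebotarev theorem, a global parameter is determined by its character of $\cZ_G$. In particular, the ideals $\fp_c$ are pairwise co-maximal.

\begin{definition}\label{def:aut}
Let $\Mod_c^\aut(G)$ consist of the smooth $G(\Ade)$-modules which are killed by $\fp_c$ and all of whose irreducible subquotients are automorphic. A representation is \emph{abstractly automorphic} if it is a direct sum of objects of these categories. We denote the resulting category by $\Mod^\aut(G)$.
\end{definition}

\begin{remark}
This category is closed under subquotients, direct sums and exterior products, and its irreducible objects are the automorphic representations. Let $\mathcal I_c$ be the family over $\cO(\TT)$ induced from the cuspidal data in $c$. By Lemma~\ref{lemma:closed} below, $\mathcal I_c$ lies in $\Mod_c^\aut(G)$. The compactly supported automorphic functions are spanned by pseudo-Eisenstein series, that is, by images of the $\mathcal I_c$. So they form an abstractly automorphic representation.

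For $\GL(2)$, Dor defines his category differently, as the modules over an algebra of automorphic functions. The two have the same irreducible objects, and we do not compare them further.
\end{remark}

\begin{lemma}\label{lemma:closed}
\begin{enumerate}
\item Let $R$ be a finitely generated commutative $\CC$-algebra, $M$ a finite $R$-module and $B\subseteq\End_R(M)$ an $R$-sub-algebra. Every simple $B$-module is a subquotient of $M/\fm M$ for some maximal ideal $\fm\subseteq R$.
\item Let $\fa_c\subseteq\cH(G(\Ade))$ be the annihilator of $\mathcal I_c$. An irreducible representation is automorphic with parameter in $c$ if and only if it is killed by $\fa_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
A simple $B$-module $L$ is killed by some $\fm$. In the $\fm$-adic completion of $B$, choose an idempotent which is non-zero on $L$ and zero on the other simple modules. It is non-zero on the completion of $M$, which is faithful. By Nakayama's lemma, it is non-zero on $M/\fm M$. This proves (1).

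For (2), an automorphic representation with parameter in $c$ is a subquotient of a fiber of $\mathcal I_c$, so it is killed by $\fa_c$. For the converse, choose a compact open subgroup $K$ under which the representation has a fixed vector. Apply (1) to the finite $Z_c$-module $\mathcal I_c^K$ and the image of the Hecke algebra of level $K$. The constituents of $\mathcal I_c/\fm\mathcal I_c$ are those of finitely many fibers over $\TT$, so Recollection~\ref{rec:global} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Let $V\in\Mod_c^\aut(H)$. By Definition~\ref{def:kernel}, the ring $\cZ_G$ acts on $f_*V$ through the map $\cZ_G\to\cZ_H$ induced by $f$. This map carries $\fp_{fc}$ into $\fp_c$, so $\fp_{fc}$ kills $f_*V$. We must show that the irreducible subquotients of $f_*V$ are automorphic. Since $f_*$ commutes with filtered colimits, we may assume that $V$ is finitely generated.

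Suppose first that $V$ is killed by the maximal ideal of a parameter $\sigma\in c$. Then $V$ is admissible. Fix a place $v$. As an $H_v$-module, $V$ is a union of modules of finite length. Their constituents are local components of constituents of $V$, so they have the form $\pi(\phi)$ with $\phi\ge\sigma_v$. By Theorem~\ref{thm:local}(3) and right exactness, the constituents of $(f_v)_*V$ have parameters $\ge f\sigma_v$. As a $G_v$-module, $f_*V$ is a quotient of a direct sum of copies of $(f_v)_*V$. This holds at every $v$, so Recollection~\ref{rec:global} shows that every irreducible subquotient of $f_*V$ is automorphic, with parameter $f\sigma$.

In general, let $K\subseteq G(\Ade)$ be compact open, and put $M=(f_*V)^K$. At each pair of levels, $Y_f$ is finitely generated over $\cZ_H$. So $M$ is a finite $Z_c$-module. Let $B\subseteq\End_{Z_c}(M)$ be the $Z_c$-algebra generated by the Hecke algebra $\cH_K$ of level $K$. For a maximal ideal $\fm\subseteq Z_c$ we have
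\[
 M/\fm M=\bigl(f_*(V/\fm V)\bigr)^K.
\]
By the previous case and Lemma~\ref{lemma:closed}, the ideal $\fa_{fc}\cap\cH_K$ kills every simple $B$-module. The Jacobson radical of $B$ is nilpotent, since $B$ is finite over a finitely generated commutative algebra. So this ideal acts nilpotently on $M$, and kills each of its simple $\cH_K$-subquotients. As $K$ was arbitrary, $\fa_{fc}$ kills every irreducible subquotient of $f_*V$. By Lemma~\ref{lemma:closed}(2), we have $f_*V\in\Mod^\aut_{fc}(G)$.

Finally, let $\pi=\bigotimes'\pi(\phi_v)$, and suppose that $\ker(\widehat H\to\widehat G)$ is central. Then $f_*\pi=\bigotimes'(f_v)_*\pi(\phi_v)$. By Theorem~\ref{thm:local}(4), each factor has a unique maximal sub-module. The distinguished vectors are the images of the functions $w^\circ$, which generate the standard modules. So there is a surjection $f_*\pi\to\bigotimes'\pi(f\phi_v)$. A vector outside its kernel generates every finite partial product containing it, and hence all of $f_*\pi$. The kernel is therefore the unique maximal sub-module.
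\end{proof}

\begin{thebibliography}{99}
\bibitem{ABV} J.~Adams, D.~Barbasch and D.~Vogan, \emph{The Langlands classification and irreducible characters for real reductive groups}, Progr. Math. 104, 1992.
\bibitem{BH} C.~Bushnell and G.~Henniart, \emph{Generalized Whittaker models and the Bernstein center}, Amer. J. Math. 125 (2003).
\bibitem{BK} C.~Bushnell and P.~Kutzko, \emph{The admissible dual of $\GL(N)$ via compact open subgroups}, Ann. of Math. Stud. 129, 1993.
\bibitem{BK2} C.~Bushnell and P.~Kutzko, \emph{Semisimple types in $\GL_n$}, Compositio Math. 119 (1999).
\bibitem{CG} N.~Chriss and V.~Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
\bibitem{Dat} J.-F.~Dat, \emph{A functoriality principle for blocks of $p$-adic linear groups}, arXiv:1603.07238.
\bibitem{DKV} P.~Deligne, D.~Kazhdan and M.-F.~Vign\'eras, \emph{Repr\'esentations des alg\`ebres centrales simples $p$-adiques}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.
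\bibitem{Dor0} G.~Dor, \emph{Exotic monoidal structures and abstractly automorphic representations for $\GL(2)$}, arXiv:2011.03313.
\bibitem{Dor} G.~Dor, \emph{Global parabolic induction and abstract automorphicity}, arXiv:2102.11820.
\bibitem{EH} M.~Emerton and D.~Helm, \emph{The local Langlands correspondence for $\GL_n$ in families}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).
\bibitem{FH} B.~Farang-Hariri, \emph{Geometric tamely ramified local theta correspondence in the framework of the geometric Langlands program}, arXiv:1501.06793.
\bibitem{HT} M.~Harris and R.~Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. 151, 2001.
\bibitem{JS} H.~Jacquet and J.~Shalika, \emph{The Whittaker models of induced representations}, Pacific J. Math. 109 (1983).
\bibitem{KL} D.~Kazhdan and G.~Lusztig, \emph{Proof of the Deligne--Langlands conjecture for Hecke algebras}, Invent. Math. 87 (1987).
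\bibitem{KX} S.~K\"onig and C.~Xi, \emph{Affine cellular algebras}, Adv. Math. 229 (2012).
\bibitem{Laf} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem{LafK} L.~Lafforgue, \emph{Noyaux du transfert automorphe de Langlands et formules de Poisson non lin\'eaires}, Jpn. J. Math. 9 (2014).
\bibitem{Lan} R.~Langlands, \emph{On the notion of an automorphic representation}, Proc. Sympos. Pure Math. 33, part 1, 1979.
\bibitem{LRS} G.~Laumon, M.~Rapoport and U.~Stuhler, \emph{$\mathcal D$-elliptic sheaves and the Langlands correspondence}, Invent. Math. 113 (1993).
\bibitem{Ro} F.~Rodier, \emph{Whittaker models for admissible representations of reductive $p$-adic split groups}, Proc. Sympos. Pure Math. 26, 1973.
\bibitem{SS} V.~S\'echerre and S.~Stevens, \emph{Smooth representations of $\GL_m(D)$ VI: semisimple types}, Int. Math. Res. Not. (2012).
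\bibitem{Sh} T.~Shintani, \emph{On an explicit formula for class-1 ``Whittaker functions'' on $\GL_n$ over $P$-adic fields}, Proc. Japan Acad. 52 (1976).
\bibitem{Sp} N.~Spaltenstein, \emph{The fixed point set of a unipotent transformation on the flag manifold}, Indag. Math. 38 (1976).
\bibitem{TX} T.~Tanisaki and N.~Xi, \emph{Kazhdan--Lusztig basis and a geometric filtration of an affine Hecke algebra}, arXiv:math/0411304.
\bibitem{Th} R.~Thomason, \emph{Algebraic K-theory of group scheme actions}, in Ann. of Math. Stud. 113, 1987.
\bibitem{Z} A.~Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ec. Norm. Sup\'er. 13 (1980).
\bibitem{Z2} A.~Zelevinsky, \emph{A $p$-adic analogue of the Kazhdan--Lusztig conjecture}, Funct. Anal. Appl. 15 (1981).
\end{thebibliography}

\end{document}
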